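\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\PP}{\mathbb P}\newcommand{\A}{\mathbb A}
\newcommand{\Qb}{\overline{\Q}}\newcommand{\LL}{\mathcal L}\newcommand{\hh}{\mathfrak h}
\newcommand{\ach}{\widehat{\mathrm{ch}}_2}\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Heights of degenerating Hodge bundles and the Hurwitz zeta function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a family of smooth projective varieties of any dimension over a curve defined over a number field, with an action of a finite cyclic group and with arbitrary degenerations. We prove the Maillot--R\"ossler formula in degree two for its total cohomology. It expresses the arithmetic second Chern character of the Hodge bundles, with their singular Hodge metrics, by logarithmic derivatives of Dirichlet $L$-functions at $-1$, up to logarithms of primes. The proof does not use analytic torsion. It rests on a Hurwitz zeta formula for the change of height under a Kummer twist, whose simplest case is the Andreasson--Berman formula for three points on the line. As applications we compute, again up to logarithms of primes, the heights of all quasi-unipotent rigid local systems on the line and the canonical heights of Teichm\"uller curves with abelian trace field.
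\end{abstract}
\maketitle

\section{Introduction}

Let $C$ be a smooth projective curve over $\Qb$ and $S$ a finite subset. Let $V$ be a filtered connection on $C\setminus S$, with regular singularities and rational exponents, all of whose complexifications are polarized complex variations of Hodge structure. If the local monodromies are unipotent, the Hodge bundles $H^p=\mathrm{gr}^p_FV$ extend canonically to $C$, and their Hodge metrics have logarithmic singularities. Thus $V$ has a \emph{degree} and a \emph{height},
\[
\delta(V):=\sum_p p\deg H^p\in\Q,\qquad \ach(V):=\sum_p\ach(\overline{H^p})\in\R/\LL .
\]
Here $\ach$ is the arithmetic degree of the second Chern character, divided by the degree of a field of definition (see Section \ref{sec:setup}). The $\Q$-span $\LL$ of the logarithms of primes absorbs the choice of integral models. For general $V$ one passes to a finite cover with unipotent monodromies and divides by its degree. We write $\equiv$ for congruence modulo $\LL$.

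\subsection{Motivation}

Suppose that $V$ is the rank two variation uniformizing a log curve $(C,\Delta)$. The Kodaira--Spencer map identifies $H^1\otimes(H^0)^{-1}$ with $K_C+\Delta$, endowed with the Petersson metric $\|d\tau\|=2\operatorname{Im}\tau$. Hence
\begin{equation}\label{eq:pet}
\hat h_{\rm Pet}(K_C+\Delta)\equiv \ach(V)/\delta(V).
\end{equation}
Up to an explicit normalization, the left hand side is the canonical height of Andreasson and Berman \cite{AB}. For modular and Shimura curves it is given by the logarithmic derivative of a Dedekind zeta function at $-1$, by work of Bost and K\"uhn \cite{Ku}, Kudla--Rapoport--Yang \cite{KRY} and Yuan \cite{Yu}. For three weighted points on $\PP^1$ it is expressed in \cite{AB} by the Hurwitz zeta function, using a limit of Selberg integrals.

The conjectures of Maillot and R\"ossler \cite{MR1,MR2}, which motivate \cite{AB}, predict such formulas for semistable families of motives of any weight. For Dirichlet characters they are proved in \cite{MR2} for abelian schemes, and for the total cohomology of a \emph{smooth} projective family with a finite group action. The tool is the equivariant arithmetic Riemann--Roch theorem. It does not apply across singular fibers, so that even the modular curve is out of its reach. Our aim is to remove the smoothness assumption over arithmetic surfaces.

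\subsection{Main results}

\subsubsection{The Maillot--R\"ossler formula with degenerations}

Let $X$ be a smooth projective variety over the function field $\Qb(C)$, with an action of $\mu_m$. Its Gauss--Manin connections split into eigenspaces $H^n(X)_a$, $a\in\Z/m$. Put
\[
\ach(X,a):=\sum_n(-1)^n\ach(H^n(X)_a),\qquad \delta(X,a):=\sum_n(-1)^n\delta(H^n(X)_a).
\]

\begin{thm}\label{thm:main}
For every even Dirichlet character $\chi$ modulo $m$,
\[
\sum_{a\in(\Z/m)^\times}\chi(a)\,\ach(X,a)=
-\Big(\frac{L'(\chi,-1)}{L(\chi,-1)}+\frac12\Big)\sum_{a\in(\Z/m)^\times}\chi(a)\,\delta(X,a)
\pmod{\Qb\cdot\LL}.
\]
Without any group action,
\[
\sum_n(-1)^n\ach(H^n(X))\equiv-\Big(\frac{\zeta'(-1)}{\zeta(-1)}+\frac12\Big)\sum_n(-1)^n\delta(H^n(X)).
\]
\end{thm}

Nothing is assumed about the dimension of $X$ or about its degenerations. Both invariants vanish on variations with finite monodromy. So for curves, complete intersections, regular surfaces and strict Calabi--Yau threefolds the theorem concerns the middle cohomology alone.

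The theorem does not settle the whole conjecture. We treat only the degree two part of the Chern character and only Dirichlet characters. As in the smooth case, we do not in general separate the cohomological degrees. We also do not determine the coefficients of the $\log p$.

\subsubsection{A Hurwitz zeta formula in every dimension}

Let $f:Y\to C$ be a projective morphism of relative dimension $d$, with $Y$ smooth, and let $D=\sum D_i$ be a reduced simple normal crossing divisor. We call $(Y,D)$ \emph{semistable} if $f^*S\le D$ and $(Y,D)$ has relative simple normal crossings over $C\setminus S$. Let $g$ be a rational function with $\operatorname{div}g=\sum k_iD_i$, and let $Y^\circ$ be the generic fiber of $Y\setminus D$. Consider the Kummer twists
\[
V_s:=\sum_n(-1)^n\big[H^n_{\rm dR}(Y^\circ,d_s)\big],\qquad d_s:=d+s\,\frac{dg}{g}.
\]
For rational $s$ we define $\ach(V_s)$ and $\delta(V_s)$ by summing over weight graded pieces. Let $Z(w,x)$ be the $1$-periodic function of $x$ which vanishes on $\Z$ and equals
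\[
Z(w,x):=\tfrac12\big(\zeta(w,x)+\zeta(w,1-x)\big)-\zeta(w)\qquad(0<x<1).
\]
Let $T$ be the dual of $\Omega^1_{Y/C}(\log D)$, put $e_{ij}:=c_{d-1}(T)\cdot D_i\cdot D_j$, and set
\begin{equation}\label{eq:xi}
\xi_s(w):=-\sum_{j\ \rm horizontal}e_{jj}\,Z(w,k_js)-\sum_{i<j\ \rm vertical}e_{ij}\,Z\big(w,(k_j-k_i)s\big).
\end{equation}

\begin{thm}\label{thm:kummer}
For every rational $s$,
\[
\ach(V_s)-\ach(V_0)\equiv\xi_s'(-1)+\tfrac12\xi_s(-1),\qquad \delta(V_s)-\delta(V_0)=-\xi_s(-1).
\]
\end{thm}

\begin{example}
Take $\overline M_{0,5}\to\overline M_{0,4}$. Given rational weights $w_1,w_2,w_3\in(0,1]$ with $2v:=\sum w_i-2>0$, choose $g^s$ with exponents $v,w_1-v,w_2-v,w_3-v$ along the four sections. The sections have self-intersection $-1$ and there are three nodes. So
\[
\xi_s(w)=Z(w,v)+\sum_iZ(w,w_i-v)-\sum_iZ(w,w_i).
\]
The connection $V_0$ is trivial, and $2(Z+\partial_wZ)(-1,x)$ is the function $\gamma(0,x)$ of \cite{AB}. By \eqref{eq:pet}, Theorem \ref{thm:kummer} gives
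\[
\hat h_{\rm Pet}\equiv\frac12-\frac{\gamma(0,v)-\sum_i\gamma(w_i-v,w_i)}{2v},
\]
in agreement with \cite[Thm 1.1]{AB}.
\end{example}

\subsubsection{Application to rigid local systems}

\begin{cor}\label{cor:rigid}
Let $V$ be an irreducible rigid local system on $\PP^1\setminus S$ with quasi-unipotent local monodromies. There are finitely many $\nu_j,x_j\in\Q$ such that $\xi(w):=\sum\nu_jZ(w,x_j)$ satisfies
\[
\ach(V)\equiv\xi'(-1)+\tfrac12\xi(-1),\qquad\delta(V)=-\xi(-1).
\]
For $m$ sufficiently divisible, the Galois conjugates $V^{(a)}$, $a\in(\Z/m)^\times$, of the local system satisfy the first formula of Theorem \ref{thm:main}.
\end{cor}

If $V$ is isomorphic to all its conjugates, the proof gives $\ach(V)\equiv-(\frac{\zeta'}{\zeta}(-1)+\frac12)\delta(V)$. For example, the mirror quintic family has $\deg H^{3,0}=1/5$ and $\deg H^{2,1}=2/5$ \cite{EKMZ}. Its height is therefore $12\zeta'(-1)-\frac12$.

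\subsubsection{Application to canonical heights}

Let $F\subset\Qb$ be a totally real abelian field. Let $A$ be an abelian scheme of dimension $[F:\Q]$ over $C\setminus S$, with real multiplication by $F$ and unipotent local monodromies. Write $H^1(A)=\bigoplus_\tau V_\tau$, where $\tau\in\mathrm{Gal}(F/\Q)$.

\begin{cor}\label{cor:teich}
Assume that $V_{\rm id}$ uniformizes $(C,S)$, and put $\lambda_\tau:=\delta(V_\tau)/\delta(V_{\rm id})$. Then
\[
\hat h_{\rm Pet}(K_C+S)=-\frac12-\frac1{[F:\Q]}\sum_{\chi}\Big(\sum_\tau\chi(\tau)\lambda_\tau\Big)\frac{L'(\chi,-1)}{L(\chi,-1)}\pmod{\Qb\cdot\LL},
\]
where $\chi$ runs over the characters of $\mathrm{Gal}(F/\Q)$.
\end{cor}

By \cite{Mo,Mc} this applies, after a finite cover, to every Teichm\"uller curve generated by an abelian differential with abelian trace field. The $\lambda_\tau$ are then Lyapunov exponents \cite{BM}. For the genus two Weierstrass curves of non-square discriminant the second exponent is $1/3$ \cite{Ba}. With $\chi$ the quadratic character, their height is thus $-\frac12-\frac23\frac{\zeta'}{\zeta}(-1)-\frac13\frac{L'}{L}(\chi,-1)$.

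\subsection{The method and related work}

We replace the Hodge metric by the flat indefinite pairing. This gives a height $\hh=\ach+\delta/2$ which does not refer to the Hodge filtration, and which can be followed as the real parameter $s$ varies. Its derivative in $s$ is a sum of logarithms of determinants of periods of the singular fibers. These determinants are products of Gamma functions, and integrating gives Theorem \ref{thm:kummer}. That theorem only compares twisted with untwisted cohomology. But together with Artin's induction theorem it shows that the error in the untwisted formula is multiplied by the degree under finite covers. Since every variety is generically a finite cover of affine space, the error vanishes.

Several ingredients have known models. Lemma \ref{lem:var} is a form of the Polyakov--Wiegmann identity. Proposition \ref{prop:family}(2) is close to the formulas for the monodromy dependence of tau functions \cite{ILP}. Lemma \ref{lem:gamma} is a variant of the determinant formulas of Varchenko, Anderson, Loeser--Sabbah \cite{LS} and Saito--Terasoma \cite{ST}. Fres\'an \cite{Fr}, following an idea of Bloch, used such formulas for cyclic covers to treat the analogous problem in degree one, the Gross--Deligne conjecture.

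\section{Setup}\label{sec:setup}

Algebraic objects are defined over a number field $K$, which is enlarged when needed. Analytic data are given for every embedding $\sigma:K\to\C$. We use additive notation for lines. A generator $e$ of a formal combination $L=\sum c_iL_i$ is a choice of generators $e_i$, and $\log\|e\|:=\sum c_i\log\|e_i\|$. If the $c_i$ are rational, the \emph{degree} of a metrized $L$ is the average over $\sigma$ of $-\log\|e\|_\sigma$. It is well defined modulo $\LL$.

\subsection{The second Chern character}

For a vector bundle $E$ on $C$ put $\Lambda(E):=\frac12\langle\det E,\det E\rangle-IC_2(E)$, with Deligne's pairing and his line $IC_2$. A Hermitian metric $h$ on $E$ induces a norm on $\Lambda(E)$, and $\ach(E,h)$ is its degree. Write $c(h):=\frac i{2\pi}\bar\partial(h^{-1}\partial h)$. For a matrix valued form of type $(1,0)$ or $(0,1)$ write $\|\beta\|^2:=\frac1{2\pi}|\int\tr\beta\wedge\beta^\dagger|$.

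We use the following facts \cite{D2,EFW}. The line $\Lambda$ commutes with base change, and its norm is continuous in families. Pull-back under a finite cover multiplies it by the degree. There is an isometry
\[
\Lambda(E\otimes L)=\Lambda(E)+\langle\det E,L\rangle+\tfrac{\rk E}2\langle L,L\rangle .
\]
For a subbundle $F$ with second fundamental form $\beta$ one has $\Lambda(E)=\Lambda(F)+\Lambda(E/F)$, with
\begin{equation}\label{eq:whitney}
\log\|\cdot\|_E=\log\|\cdot\|_F+\log\|\cdot\|_{E/F}+\tfrac12\|\beta\|^2 .
\end{equation}
Along a path of metrics,
\begin{equation}\label{eq:anomaly}
\frac d{dt}\log\|\cdot\|_h=\frac12\int\tr\big(h^{-1}\dot h\,c(h)\big).
\end{equation}
By smoothing, these formulas extend to continuous, piecewise smooth metrics. Then $c(h)$ is a measure.

\subsection{Singular Hodge metrics}

Choose a complete flag of algebraic subbundles of $H^p$, with metrized quotients $\overline L_a$. Let $\beta$ be the off-diagonal part of $\bar\partial$ in the associated orthogonal splitting. We put
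\begin{equation}\label{eq:def}
\ach(\overline{H^p}):=\tfrac12\sum_a\overline L_a^{\,2}-\tfrac12\|\beta\|^2,
\end{equation}
with the averaging convention above. The metrics on the $L_a$ have finite Dirichlet energy, so $\overline L_a^{\,2}$ is defined by \cite{Bo}. Formula \eqref{eq:def} is the value forced by \eqref{eq:whitney}. Its finiteness and independence of the flag are checked in Proposition \ref{prop:hodge}.

\subsection{Connections of Hodge type}

We regard connections on open subsets of $C$ as connections over $\Qb(C)$. Such a connection is \emph{of Hodge type} if it is regular singular with rational exponents, and every irreducible constituent of every complexification underlies a polarizable complex variation of Hodge structure. On an irreducible local system this variation is unique up to a shift. Gauss--Manin connections of smooth varieties and their subquotients are of Hodge type \cite[Prop.~1.13]{D3}.

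Let $\mathcal K(C)$ be the Grothendieck group of such connections. A shift does not change $\delta$, since $\sum\deg H^p=0$. So $\delta$, averaged over embeddings, defines a homomorphism $\mathcal K(C)\to\Q$.

\section{The height of a flat pairing}

\subsection{Pairings}

Let $E,E'$ be holomorphic bundles on a compact Riemann surface. Let $q:E\otimes\overline{E'}\to\C$ be a non-degenerate pairing, continuous and piecewise smooth. In frames we write $q(v,v')=v'^*qv$. The pairing defines a connection $D_q=d+q^{-1}\partial q$ on $E$, and we put $c(q):=\frac i{2\pi}\bar\partial(q^{-1}\partial q)$.

Choose a metric $h$ on $E$. Let $h':=qh^{-1}q^*$ be the dual metric on $E'$, and let $u:=h'^{-1}q$, which is an isometry $E\to E'$. On $\Lambda(E,E'):=\frac12(\Lambda(E)+\Lambda(E'))$ define
\begin{equation}\label{eq:qnorm}
\log\|\cdot\|_q:=\log\|\cdot\|_{h,h'}-\tfrac14\|\bar\partial u\|^2 .
\end{equation}

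\begin{lem}\label{lem:var}
The norm $\|\cdot\|_q$ is independent of $h$, and
\[
\frac d{dt}\log\|\cdot\|_q=\frac12\re\int\tr\big(q^{-1}\dot q\,c(q)\big).
\]
If $F\subset E$ and its orthogonal $F^\perp\subset E'$ are holomorphic subbundles, then $\Lambda(E,E')=\Lambda(F,E'/F^\perp)+\Lambda(E/F,F^\perp)$ isometrically.
\end{lem}

\begin{proof}
Let $q$ and $h$ both vary. Put $a=q^{-1}\dot q$, $b=h^{-1}\dot h$ and $\omega=D_q-D_h$. Write $(x,\Phi):=\re\frac i{2\pi}\int\tr(x\Phi)$.

The map $u$ transports $\bar\partial_{E'}$ to $\bar\partial-\omega^\dagger$, so $\|\bar\partial u\|=\|\omega\|$. It transports $h'^{-1}\dot h'$ to $a+a^\dagger-b$. With $F_h$ the curvature of $h$, formula \eqref{eq:anomaly} gives
\[
4\frac d{dt}\log\|\cdot\|_{h,h'}=(b,F_h)+\big(2a-b,\ F_h+\bar\partial\omega-\partial_h\omega^\dagger-[\omega,\omega^\dagger]\big).
\]
Since $\dot\omega=\partial_h(a-b)+[\omega,a]$, integration by parts gives
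\[
\frac d{dt}\|\omega\|^2=-2(a-b,\partial_h\omega^\dagger)-\big(2a-b,[\omega,\omega^\dagger]\big).
\]
The difference is $2(a,F_h+\bar\partial\omega)-(b,\bar\partial\omega+\partial_h\omega^\dagger)$. The last term vanishes because both entries are self-adjoint. This proves the first two claims.

For the last claim, $u$ is block diagonal for the orthogonal splittings. The off-diagonal blocks of $\bar\partial u$ are the second fundamental forms of $F$ and $F^\perp$. Their contributions to \eqref{eq:qnorm} cancel those from \eqref{eq:whitney}.
\end{proof}

\subsection{Flat pairs}

A \emph{flat pair} $(V,V',q)$ on $C\setminus S$ consists of two regular singular connections with real exponents and a non-degenerate horizontal pairing. Near each $x\in S$ choose a coordinate $z$, such that the closed unit discs are disjoint.

A \emph{local model} at $x$ is a pair of meromorphic frames in which the connections are $d+R\,dz/z$ and $d+R'\,dz/z$, and
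\[
q=J|z|^{2R},\qquad JR=R'^*J,
\]
for constant matrices $R,R',J$. Local models exist. Indeed, take the Deligne extensions \cite{D1} of $V$ and $V'$ for one set of representatives of $\R/\Z$. In their normal frames $q=\bar z^{R'^*}Jz^R$, and single-valuedness gives $JR=R'^*J$.

The frames define extensions $E,E'$ to $C$. Let $\tilde q$ be the pairing equal to $J$ on the discs and to $q$ elsewhere. Then $c(\tilde q)$ is $-R$ times the uniform probability measure on each unit circle. Let $E_{x,\alpha}$ and $E'_{x,\alpha}$ be the generalized eigenspaces of the residues, of dimension $r_{x,\alpha}$. Define
\begin{equation}\label{eq:line}
\Lambda(V,V'):=\Lambda(E,E')+\sum_{x,\alpha}\frac\alpha2\big(\det E_{x,\alpha}+\det E'_{x,\alpha}\big)+\sum_{x,\alpha}\frac{\alpha^2r_{x,\alpha}}2\,T_xC .
\end{equation}
The first term carries $\|\cdot\|_{\tilde q}$. A generator of $\det E_{x,\alpha}+\det E'_{x,\alpha}$ has as its norm the modulus $P_{x,\alpha}$ of the determinant of the corresponding block of $J$. Finally $\|\partial_z\|=1$.

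\begin{lem}\label{lem:gauge}
The metric on \eqref{eq:line} is independent of the coordinates. Different local models give isometric lines. The isometries are algebraic: they are defined over any field over which the connections, the extensions and the exponents are defined.
\end{lem}

\begin{proof}
Compare two pairings $Je^{R\varphi_0}$ and $Je^{R\varphi_1}$ which agree outside a disc. By Lemma \ref{lem:var}, the log-norm on $\Lambda(E,E')$ changes by
\[
-\tfrac14\tr R^2\int(\varphi_1-\varphi_0)\,dd^c(\varphi_0+\varphi_1),\qquad dd^c=\tfrac i{2\pi}\partial\bar\partial .
\]
So replacing $z$ by $z/r$ changes the three terms of \eqref{eq:line} by $-\frac12$, $1$ and $-\frac12$ times $\tr R^2\log r$, which sum to zero. For two coordinates with the same differential at $x$, truncation at radius $r$ gives $\varphi_1-\varphi_0=O(r)$. Letting $r\to0$ proves the first claim.

Any two local models are related by constant changes of frame and by steps of the following kind, or their inverses. Write $E=A\oplus B$ on the disc, where $A$ is the block of one exponent $\alpha$ and has rank $r$. Replace $E$ by $E_1=zA\oplus B$, and likewise for $E'$. Choose an algebraic subbundle $F\subset E$ with $F_x=A_x$. Then $E_1/F(-x)=E/F$, which gives an algebraic isomorphism
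\begin{equation}\label{eq:hecke}
\Lambda(E_1)=\Lambda(E)-\det A_x+\tfrac r2T_xC .
\end{equation}
The exponent $\alpha$ becomes $\alpha+1$, and $\det A_x$ becomes $\det A_x-rT_xC$. Hence the line \eqref{eq:line} is unchanged.

To compare norms, take $h$ constant and block diagonal on the disc. Let $h_1$ agree with $h$ outside the disc and be constant in the new frame inside it. The terms $\|\bar\partial u\|^2$ agree, so it suffices to show that \eqref{eq:hecke} is an isometry for $h$ and $h_1$.

If $F=A$ on the whole disc, this follows from \eqref{eq:whitney} and the tensor product formula, with $\|1\|=\min(|z|,1)$ on $\OO(x)$. In general, shrink the disc so that $F$ is the graph of a holomorphic map $n:A\to B$ with $n(0)=0$. Transport $h$ and $h_1$ on the disc by $1+tn$, for $0\le t\le1$, keeping them equal outside. Both metrics stay flat inside the disc. The measure $c(h_1)-c(h)$ lives on the circle and is a multiple of the projection onto the graph of $tn$ along $B$. There $h^{-1}\dot h$ is off-diagonal. So by \eqref{eq:anomaly} the norm of \eqref{eq:hecke} does not depend on $t$.
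\end{proof}

When $V,V'$ are defined over $K$ and have rational exponents, let $\hh(V,V',q)\in\R/\LL$ be the degree of \eqref{eq:line}. Adding points to $S$ does not change it.

\begin{prop}\label{prop:h}
There is a homomorphism $\hh:\mathcal K(C)\to\R/\LL$ such that $\hh(V)=\hh(V,V',q)$ for every such flat pair with $V$ of Hodge type. For a finite morphism $\pi$ of curves, $\hh\circ\pi^*=\deg\pi\cdot\hh$ and $\hh\circ\pi_*=\hh$.
\end{prop}

\begin{proof}
For fixed $V,V'$ and $\sigma$, the possible pairings form a torsor under the connected group $\mathrm{Aut}(V_\sigma)$. Along a path, $a=q^{-1}\dot q$ is horizontal. So in Deligne's frames it is constant and commutes with $R$. The first term of \eqref{eq:line} varies by $-\frac12\re\sum_x\tr(aR)$, and the second by $\frac12\re\sum_{x,\alpha}\alpha\tr(a|E_{x,\alpha})$. These cancel, because $a$ times the nilpotent part of $R$ is nilpotent. Thus the height does not depend on $q$.

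For irreducible $V$ put $\hh(V):=\hh(V,V,Q)$, with $Q$ a polarization, and extend additively. Now consider a general pair. The orthogonal of the socle of $V$ is the radical of $V'$, and both are algebraic. Deligne's extension is an exact functor. So Lemma \ref{lem:var} reduces us to semisimple $V$. In that case $V'_\sigma\cong\overline{V_\sigma}^{\,\vee}\cong V_\sigma$, hence $V'\cong V$ over $\Qb$, and we may replace $q$ by a sum of polarizations.

A local model pulls back to a local model in the coordinate $z^{1/e}$. This gives the formula for $\pi^*$. The formula for $\pi_*$ follows by pulling back to a Galois closure.
\end{proof}

\subsection{Comparison with the Hodge metric}

\begin{prop}\label{prop:hodge}
For $V$ as in the introduction, $\hh(V)\equiv\ach(V)+\frac12\delta(V)$.
\end{prop}

\begin{proof}
We may assume that the monodromies are unipotent. In Deligne's frame the polarization $Q$ is a polynomial in $y=-\log|z|$. By the nilpotent orbit theorem \cite{Sch}, the filtration $F(z)$ extends holomorphically to $z=0$, and $(Q(y),F(0))$ is a polarized Hodge structure for large $y$.

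The Hodge metric $h$ is a rational function of $Q(y)$, $F(z)$ and $\overline{F(z)}$, whose denominators do not vanish identically in $y$ at $z=0$. Hence $h$ equals a rational function of $y$ up to $O(|z|y^N)$, and the same holds after applying $z\partial_z$. For a complete flag refining $F$, the weights of the graded pieces therefore have gradient $O(1/(|z|y))$. So they have finite energy.

Let $Q_r$ be the truncation of $Q$ at radius $r$. For small $r$ it defines, together with $F(z)$, a decomposition and a positive metric $h_r$. This metric equals $h$ for $|z|\ge r$. Inside the discs, $h_r$, its inverse and its first derivatives are $O(|\log r|^N)$. So as $r\to0$ the weights converge in energy, and the discs contribute $o(1)$ to $\|\beta\|^2$. Thus \eqref{eq:def} is the limit, a priori in $[-\infty,\infty)$, of the numbers $\ach(H^p,h_r)$. In particular it is independent of the flag.

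Apply \eqref{eq:qnorm} to $Q_r$ and $h_r$. Then $h'=h_r$, and $u$ acts by $(-1)^p$ on the $p$th summand. Outside the discs, the off-diagonal part of $\bar\partial$ in the Hodge decomposition is $\theta^\dagger$, the adjoint of the Higgs field. So $|\bar\partial u|=2|\theta|$ there. Letting $r\to0$ and using \eqref{eq:whitney},
\[
\hh(V)\equiv\Big(\sum_p\ach(\overline{H^p})-\tfrac12\|\theta\|^2\Big)+\|\theta\|^2 .
\]
Finally $\|\theta\|^2=\sum_p\deg F^p=\delta(V)$, by Griffiths' curvature formula and \cite{Pe}. This also shows that every term is finite.
\end{proof}

\section{Variations with respect to the exponents}

An \emph{elementary} function is a finite sum $\sum a_j(s)\log|f_j(s)|$ with $a_j\in\Q[s]$ and $f_j\in\Q(s)^\times$. We write $\Phi\sim\Psi$ if $\Phi-\Psi=r+\sum a_j\log|f_j|$ with $r\in\R(s)$, $a_j\in\R[s]$ and $f_j\in\C(s)^\times$. A function defined outside a discrete subset of $\R$ is \emph{regular} if at every $s_0\in\R$ it has a two-sided expansion
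\[
\Phi(s)=c\log|s-s_0|+\Phi^*(s_0)+o(1).
\]
Elementary functions are regular, and they satisfy $\Phi^*(s_0)\equiv0$ for rational $s_0$.

Let $U=\PP^1\setminus S$. A \emph{family} consists of two regular singular connections $V,V'$ on $U_{K(s)}$, with exponents in $\Q+\Q s$, and of horizontal pairings $q_s$ for real $s$. We require the following. For each bounded interval $I$, the connections extend to vector bundles with relative connection on $U\times\A^1_K$, on which $q_s$ is non-degenerate and real-analytic for $s\in I$.

Fix rational coordinates at the points of $S$. Choose Deligne extensions over $K(s)$, and generators over $K(s)$ of the lines in \eqref{eq:line}. For $s$ outside a discrete set they specialize to a generator $e(s)$. Let $H(s)$ be the average over $\sigma$ of $-\log\|e(s)\|$.

\begin{prop}\label{prop:family}
\begin{enumerate}
\item Up to an elementary function, $H$ depends only on the isomorphism class of the family.
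\item $H'\sim-\frac12\sum_{x,\alpha}\frac{d\alpha}{ds}\log P_{x,\alpha}$, averaged over $\sigma$.
\item $H$ is regular, and $H^*(s_0)\equiv\hh(V_{s_0},V'_{s_0},q_{s_0})$ for rational $s_0$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) follows from Lemma \ref{lem:gauge} over $K(s)$, by taking norms down to $\Q(s)$.

(2) Over $K(s)$ the bundles $E,E'$ are sums of line bundles $\OO(n)$. So we may regard them as independent of $s$. In fixed frames on a disc, $\tilde q=G'^*JG$, where $G,G'$ are holomorphic and $G(0)=G'(0)=1$. Moreover $c(\tilde q)$ is $-G^{-1}RG$ times the uniform measure on the circle. In the formula of Lemma \ref{lem:var}, the terms containing $\dot G$ or $\dot G'$ vanish by the mean value property. The log-norm of a constant generator of $\Lambda(E,E')$ therefore has derivative
\[
-\tfrac12\re\sum_x\tr(RJ^{-1}\dot J).
\]
Passing to Jordan bases of $R$ and $R'$ over $K(s)$ changes this by a rational function. In such bases the nilpotent parts $N,N'$ are constant and $JN=N'^*J$. Hence $J^{-1}\dot J$ commutes with $N$, and $\tr(NJ^{-1}\dot J)=0$. The derivative becomes $-\frac12\sum\alpha\,(\log P_{x,\alpha})'$. Adding the derivative of $\frac12\sum\alpha\log P_{x,\alpha}$ and changing the sign gives (2).

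(3) Let $A$ be the local ring of $\A^1$ at $s_0$. We take it over $K$ if $s_0$ is rational, and over $\C$, for each $\sigma$, otherwise. By (1) we may use the exponents with $\alpha(s_0)\in[0,1)$.

The Deligne extension over the fraction field and the given bundle on $U_A$ glue to a bundle on the complement of finitely many closed points of the regular surface $\PP^1_A$. This bundle and its logarithmic connection extend to $\PP^1_A$. Near $s_0$ no two exponents differ by a non-zero integer. Hence the special fiber is a Deligne extension, and the normal frames depend holomorphically on $s$. It follows that $\tilde q$ and the norm on $\Lambda(E,E')$ are continuous at $s_0$, and that $J$ is real-analytic.

Consider all the exponents at $x$ with a given value $\alpha(s_0)=\alpha_0$. They define direct summands of $E_x$ and $E'_x$ over $A$. Let $P$ be the modulus of the determinant of $J$ on these summands, in bases over $A$. Then $P$ is continuous and positive at $s_0$, and $\prod P_{x,\alpha}=|f|P$ for some $f$ in the fraction field of $A$. Each $\log P_{x,\alpha}$ is $O(\log|s-s_0|)$. Therefore
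\[
\sum\alpha\log P_{x,\alpha}=\alpha_0\log P(s_0)+\alpha_0\log|f(s)|+o(1),
\]
which proves (3).
\end{proof}

The next lemma lets us ignore all the terms hidden in the relation $\sim$.

\begin{lem}\label{lem:diff}
If $\Phi$ is regular, $\Phi'\sim0$ and $\Phi(s+1)-\Phi(s)$ is elementary, then $\Phi$ is an elementary function plus a constant.
\end{lem}

\begin{proof}
Write $\Phi(s+1)-\Phi(s)=b+\sum a_P\log|P|$, where $b$ is a polynomial with coefficients in $\LL$ and the $P\in\Q[s]$ are monic and irreducible. After subtracting an elementary function from $\Phi$, we may assume that $b=0$ and that no two $P$ are integer translates of each other. Then no two of their roots differ by an integer.

For large $N$ the derivative $\rho=\Phi^{(N)}$ is a rational function. The poles of $\rho(s+1)-\rho(s)$ are exactly the roots of those $P$ with $a_P\ne0$. But such a difference cannot have exactly one pole in a coset of $\Z$. So all the $a_P$ vanish, $\Phi$ is periodic, and $\rho$ is constant.

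In $\rho$, a pole of the rational part of $\Phi'$ would give a pole of order at least $N$, and a non-constant logarithm would give a pole of smaller order. So $\Phi'$ is a polynomial, and it is constant by periodicity. Regularity excludes jumps, so the periodic function $\Phi$ is constant.
\end{proof}

\section{Kummer twists and the Hurwitz zeta function}

\subsection{Determinants of periods}

Let $M$ be a smooth complex projective variety and $B=\sum B_j$ a simple normal crossing divisor. Let $g$ be a rational function with $\operatorname{div}g=\sum m_jB_j$. Open strata are marked by $\circ$, and $e(\cdot)$ is the Euler characteristic.

For real $s$ the map $\omega\mapsto|g|^{2s}\bar\omega$ induces an antilinear isomorphism
\[
\kappa:H^*(M^\circ,d_s)\to H^*(M^\circ,d_{-s}).
\]
It is complex conjugation on the underlying local systems. Let $\det\kappa$ be its alternating determinant in algebraic bases depending rationally on $s$. Put $l(x):=\Gamma(x)/\Gamma(1-x)$.

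\begin{lem}\label{lem:gamma}
$\log|\det\kappa|\sim-\sum_{m_j\neq0}e(B_j^\circ)\log|l(m_js)|$.
\end{lem}

\begin{proof}
Choose compact cycles on the infinite cyclic cover defined by $\log g$ which form bases of twisted homology for generic $s$. The periods $\int g^s\omega$ are entire functions of order at most one. If $\Pi(s)$ is the alternating determinant of the period matrices, then $\det\kappa=\overline{\Pi(\bar s)}/\Pi(-s)$. So $\det\kappa$ extends to a meromorphic function of order at most one. We compute its divisor.

Let $N=\sum N_jB_j\ge0$ be supported where $m_j\ne0$. The complex
\[
K_N:=R\Gamma\big(\Omega^\bullet_M(\log B)(N),d_s\big)
\]
is perfect over $\C[s]$. Let $e_N$ generate its determinant. On the quotient of sheaf complexes defining $K_N/K_{N-B_j}$, the residue along $B_j$ is a homotopy from zero to multiplication by $m_js-N_j$. We also have $\sum_p(-1)^p\chi(\Omega^p_{B_j}(\log)(N))=e(B_j^\circ)$. Computing the determinant with this homotopy gives, up to a constant,
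\[
e_N=\prod_j\prod_{\nu=1}^{N_j}(m_js-\nu)^{e(B_j^\circ)}\,e_0 .
\]
On a given bounded set of $s$, and for $N$ large, no residue is a positive integer. Then $K_N$ computes the cohomology of the local system \cite[II.3.13]{D1}. So $\det\kappa$ has no zeros or poles there when it is expressed in the generators $e_N(s)$ and $e_N(-s)$.

In the generators $e_0(\pm s)$ it therefore has the same divisor as
\[
\prod_j\big(\Gamma(1-m_js)/\Gamma(1+m_js)\big)^{e(B_j^\circ)}.
\]
By Hadamard's theorem the ratio of the two functions is $e^{a+bs}$.
\end{proof}

\subsection{The family of Kummer twists}

We return to the setting of Theorem \ref{thm:kummer} and write $\Omega^p:=\Omega^p_{Y/C}(\log D)$. Let $V^n$ be the $n$th twisted Gauss--Manin connection over $K(s)$, and let $V'^n(s):=V^n(-s)^\vee$. Applying $\kappa$ on the fibers gives a horizontal pairing $q(v,\lambda)=\overline{\lambda(\kappa v)}$.

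Given a bounded interval $I$, take $N$ large. Over $(C\setminus S)\times\A^1$ consider the coherent sheaves $R^nf_*(\Omega^\bullet(ND),d_s)$. Near $\pm I$ they compute twisted cohomology, so $\kappa$ is an isomorphism depending analytically on $s$. Their quotients by torsion are locally free. Indeed, the locus where this fails is finite and is invariant under the connection. These quotients provide the extensions required in Section 4.

At a rational $s_0$, the kernel and the cokernel of $s-s_0$ on a torsion part have the same class. They occur in adjacent degrees of $V_{s_0}$. So the alternating sum of the fibers of the locally free quotients equals $V_{s_0}$ in $\mathcal K(C)$.

For $D_i$ vertical and $j\neq i$, put $m_{ij}:=k_j$ if $D_j$ is horizontal, and $m_{ij}:=k_j-k_i$ if $D_j$ is vertical.

\begin{lem}\label{lem:limit}
The connections $V^n$ are regular singular. Their exponents at $x\in S$ are among the $k_is$ with $D_i\subset f^{-1}(x)$. For each integer $k$,
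\[
\sum_n(-1)^n\log P^n_{x,ks}\sim-\sum_{\substack{D_i\subset f^{-1}(x)\\k_i=k}}\ \sum_{j:\,m_{ij}\ne0}e(D_{ij}^\circ)\log|l(m_{ij}s)|.
\]
\end{lem}

\begin{proof}
The sheaves $E^n=R^nf_*(\Omega^\bullet,d_s)$ over $K(s)$ carry logarithmic connections. Resolve $\OO_{f^{-1}(x)}$ by the sheaves $\OO_{D_I}$, where $D_I$ runs over the intersections of components of the fiber. This gives a spectral sequence over $K(s)$ from the groups
\[
\Psi_I:=\mathbb H^*(D_I,\Omega^\bullet|_{D_I})
\]
to the cohomology of the derived fiber at $x$.

For $i\in I$, the residue along $D_i$ splits the sequence defining the Gauss--Manin residue on $\Psi_I$, and its commutator with $d_s$ is $k_is$. So the Gauss--Manin residue acts on $\Psi_I$ by $k_is$. Torsion in $E^n$ would produce two eigenvalues differing by a non-zero integer. Hence $E^n$ is a Deligne extension with the stated exponents.

Fix an embedding and a general irrational $s$. Near the fiber, replace $g$ by $gz^{-k}$. This does not change $J$, so we may assume $k=0$. Then the block of $J$ in question is the matrix of $\kappa$ on the unipotent nearby cohomology, where a flat section $z^{-R}v$ is identified with $v\in E^n_{x,0}$.

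Let $\psi$ be the complex of unipotent nearby cycles of the direct image to $Y$ of the local system of $g^s$. Let $Y_0$ be the union of the components of the fiber with $k_i=0$. The identification above is induced by Steenbrink's maps \cite{St,SZ}
\[
\psi\ \simeq\ \Omega_Y^\bullet(\log D)[\log z]\big|_{f^{-1}(x)}\ \xrightarrow{\ \log z\,\mapsto\,0\ }\ \Omega^\bullet\otimes\OO_{Y_0}.
\]
They are quasi-isomorphisms, and so are their restrictions to the $D_I\subset Y_0$. This is a local statement. At a point of a component with $k_j\neq0$ all three complexes are acyclic. At any other point $g^s$ is single-valued, and we are in the untwisted case.

So the eigenvalue zero part of our spectral sequence is the Mayer--Vietoris sequence of $\psi$. It is therefore compatible with $\kappa$. The group $\Psi_I$ is the twisted cohomology of a principal $(S^1)^{|I|-1}$-bundle over $D_I^\circ$. The Leray spectral sequence of this bundle is also defined over $K(s)$, and it starts from
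\[
H^*(D_I^\circ,d_s)\otimes\textstyle\bigwedge^*\C^{|I|-1}.
\]
The second factor is spanned by products of classes $dy_i/y_i$, on which conjugation acts by signs. For $|I|\ge2$ it has Euler characteristic zero, so these terms do not contribute to the determinant.

For $I=\{i\}$ apply Lemma \ref{lem:gamma} to $D_i$. In terms of the original $g$, the function $gz^{-k_i}$ has order $m_{ij}$ along $D_i\cap D_j$. The resulting identity extends from general $s$ by continuity.
\end{proof}

The residues along $D_i$ and $D_j$ give trivial quotients of $\Omega^1$. Together with $\operatorname{div}g\cdot D_j\cdot c_{d-1}(T)=0$, they show that
\begin{equation}\label{eq:chern}
\begin{gathered}
e_{ij}=e(D_{ij}^\circ)\quad(i\ne j,\ i\text{ vertical}),\qquad e_{ij}=0\quad(i\neq j\text{ both horizontal}),\\
c_d(T)\cdot D_j=0,\qquad \sum_{i\ \rm vertical}k_ie_{ij}=-k_je_{jj}\qquad(j\text{ horizontal}).
\end{gathered}
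\end{equation}

\subsection{Proof of Theorem \ref{thm:kummer}}

By Proposition \ref{prop:hodge} it is enough to prove
\begin{equation}\label{eq:two}
\hh(V_s)-\hh(V_0)\equiv\xi'_s(-1),\qquad\delta(V_s)-\delta(V_0)=-\xi_s(-1).
\end{equation}
Write \eqref{eq:xi} as $\xi_s(w)=\sum_k\nu_kZ(w,ks)$, a finite sum over non-zero integers $k$.

\subsubsection{The height}
Choose a finite map $\pi:C\to\PP^1$ unramified at $S$. The pairs $(\pi_*V^n,\pi_*V'^n)$ are families in the sense of Section 4. Let $H$ be the alternating sum of their functions. By Propositions \ref{prop:family}(3) and \ref{prop:h}, $H^*(s)\equiv\hh(V_s)$ for rational $s$. Multiplication by $g$ identifies the family at $s+1$ with the family at $s$, compatibly with $\kappa$. So $H(s+1)-H(s)$ is elementary.

The ramification of $\pi$ contributes only constant exponents. Proposition \ref{prop:family}(2) and Lemma \ref{lem:limit} therefore give
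\[
H'(s)\sim\frac12\sum_{i\ \rm vertical}k_i\sum_{j:\,m_{ij}\neq0}e_{ij}\log|l(m_{ij}s)|\sim\frac12\sum_k k\nu_k\log|l(ks)| .
\]
The second step uses \eqref{eq:chern} and $l(x)l(-x)=-x^{-2}$.

Put $G(x):=\frac12\big(x^2-x+\int_0^x\log|l|\big)$ for $x\in\R$. By Lerch's formula,
\[
\partial_x\zeta'(-1,x)=x-\tfrac12+\log\frac{\Gamma(x)}{\sqrt{2\pi}},
\]
so $G(x)=\partial_wZ(-1,x)$ on $[0,1]$. Moreover $G(x+1)-G(x)=x\log|x|$. Hence $G(x)\equiv\partial_wZ(-1,x)$ for every rational $x$.

Lemma \ref{lem:diff} applies to $H(s)-\sum\nu_kG(ks)$. Comparing the constant terms at $s$ and at $0$ gives the first formula in \eqref{eq:two}.

\subsubsection{The degree}
For rational $s$ and real $t$ put
\[
N_t:=\lfloor s\operatorname{div}g+tf^*S\rfloor=s\operatorname{div}g+tf^*S-\sum a_iD_i .
\]
Thus $a_i=\{k_is\}$ for horizontal $D_i$, and $a_i=\{k_is+t\}$ for vertical $D_i$.

For a proper, log smooth and exact morphism to a log curve, logarithmic de Rham cohomology is the canonical extension, and the Hodge spectral sequence degenerates with locally free terms, in the Kummer \'etale sense \cite[\S\S6--7]{IKN}. Apply this to the cyclic cover defined by $g^s$ and take eigenspaces. It follows that $R^qf_*(\Omega^p(N_t))$ is the $p$th Hodge bundle of the extension of $H^{p+q}_{\rm dR}(Y^\circ,d_s)$ with exponents in $[-t,1-t)$.

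Averaging over $t\in[0,1]$ gives its parabolic degree, which is the normalized degree on a unipotent cover. These degrees are additive for the weight filtration \cite{SZ}. Hence
\[
\delta(V_s)=\int_0^1\sum_p(-1)^pp\,\deg Rf_*(\Omega^p(N_t))\,dt .
\]
We use the identity \cite{BCOV}
\[
\mathrm{Td}(T)\sum_p(-1)^pp\,\mathrm{ch}(\Omega^p)=-c_{d-1}+\tfrac d2c_d-\tfrac1{12}c_1c_d,
\]
where $c_k=c_k(T)$. By Grothendieck--Riemann--Roch the integrand equals
\[
\int_Y\Big(-c_{d-1}+\frac d2c_d-\frac{c_1c_d}{12}\Big)e^{(t-\frac12)f^*S}\prod_i\Big(1-B_1(a_i)D_i+\frac{B_2(a_i)}2D_i^2\Big),
\]
with $B_1,B_2$ the Bernoulli polynomials.

The term containing $f^*S$ is $t-\frac12$ times a number independent of $t$, so it averages to zero. So does every other term involving exactly one vertical index. For two vertical indices,
\[
\int_0^1B_1(a_i)B_1(a_j)\,dt=\tfrac12B_2(\{(k_j-k_i)s\}).
\]
Using \eqref{eq:chern} we obtain
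\[
\delta(V_s)=\text{const}-\frac12\sum_{j\ \rm horizontal}e_{jj}B_2(\{k_js\})-\frac12\sum_{i<j\ \rm vertical}e_{ij}B_2(\{(k_j-k_i)s\}).
\]
Since $Z(-1,x)=\frac12(B_2(0)-B_2(\{x\}))$, this is the second formula in \eqref{eq:two}.\qed

\medskip

Now let $Y^\circ$ be any smooth quasi-projective variety over $\Qb(C)$, and $g$ a unit on it. After a finite base change there is a semistable model \cite{KKMS}. Dividing by the degree of the base change, we see that \eqref{eq:two} holds for $(Y^\circ,g)$, with $\xi_s=\sum\nu_kZ(\cdot,ks)$ for some $\nu_k\in\Q$ independent of $s$.

\section{The Maillot--R\"ossler formula}

For a smooth variety $X$ over $\Qb(C)$ put $[X]:=\sum(-1)^n[H^n_{\rm dR}(X)]\in\mathcal K(C)$. By the Gysin sequence this class is additive for stratifications into smooth pieces, also equivariantly. For an even character $\chi$, with primitive $L$-function $L(\chi,w)$, put
\[
\epsilon_\chi:=\hh+\frac{L'(\chi,-1)}{L(\chi,-1)}\,\delta .
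\]
We write $\epsilon$ for the trivial character. Note that $L(\chi,-1)$ is algebraic and non-zero, and that removing Euler factors changes $L'/L$ by an element of $\Qb\cdot\LL$.

For $x\in\frac1m\Z$, the distribution relations for the Hurwitz zeta function give
\begin{equation}\label{eq:dist}
\sum_{a\in\Z/m}Z(w,ax)=\eta(w)\zeta(w),\qquad\sum_{a\in(\Z/m)^\times}\chi(a)Z(w,ax)=\eta_\chi(w)L(\chi,w).
\end{equation}
Here $\eta$ and $\eta_\chi$ are finite sums $\sum c_rr^w$ with $r\in\Q_{>0}$, and the $c_r$ lie in $\Q$ and in $\Q(\chi)$ respectively. Their derivatives at $-1$ thus lie in $\LL$ and in $\Q(\chi)\cdot\LL$.

\subsection{The trivial character}

\begin{prop}\label{prop:trivial}
$\epsilon([X])\equiv0$ for every smooth variety $X$ over $\Qb(C)$.
\end{prop}

\begin{proof}
We use induction on $d=\dim X$. By additivity, $\epsilon([X])$ depends, for irreducible $X$ of dimension $d$, only on the function field $M$. Denote it by $\epsilon(M)$.

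A cyclic extension $M'/M$ of degree $m$ comes from a cover $y^m=g$ of a smooth $Y^\circ$, with $g$ a unit. The class of this cover is $\sum_{a\in\Z/m}V_{a/m}$. So \eqref{eq:two} and \eqref{eq:dist} give $\epsilon(M')\equiv m\,\epsilon(M)$.

Next let $M'/M$ be Galois with group $\Gamma$, realized by an \'etale cover $X'\to X$. By Artin's theorem, the trivial character of $\Gamma$ equals $\sum c_\Sigma\operatorname{Ind}_\Sigma^\Gamma1$, where the $\Sigma$ are cyclic subgroups and $c_\Sigma\in\Q$. Hence $[X]=\sum c_\Sigma[X'/\Sigma]$ and $\sum c_\Sigma/|\Sigma|=1/|\Gamma|$. The cyclic case now gives $\epsilon(M')\equiv|\Gamma|\,\epsilon(M)$.

Any $M$ is finite over $M_0=\Qb(C)(x_1,\dots,x_d)$, and $\epsilon(M_0)=\epsilon([\A^d])\equiv0$. Take an extension $M'$ of $M$ which is Galois over $M_0$. Then $\epsilon(M')\equiv0$. Since $\R/\LL$ has no torsion, $\epsilon(M)\equiv0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

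We show, for every $c\in\Z/m$, that
\begin{equation}\label{eq:general}
\sum_{a\in(\Z/m)^\times}\chi(a)\,\epsilon_\chi([X]_{ac})=0\pmod{\Q(\chi)\cdot\LL}.
\end{equation}
Stratify $X$ into smooth invariant pieces, each of which is a torsor $y^{m'}=g$ over a smooth $Y^\circ$, under a quotient $\mu_{m'}$ of $\mu_m$. For such a piece, either all the eigenspaces of weight $ac$ vanish, or their classes are the $V_{ac/m}$.

By \eqref{eq:two} and \eqref{eq:dist}, the contribution of the piece to \eqref{eq:general} is $\sum_a\chi(a)\epsilon_\chi(V_0)$. This is zero if $\chi$ is non-trivial. If $\chi$ is trivial it vanishes by Proposition \ref{prop:trivial}.

Theorem \ref{thm:main} follows from the case $c=1$, together with Propositions \ref{prop:hodge} and \ref{prop:trivial}.\qed

\section{Applications}

\subsection{Rigid local systems (proof of Corollary \ref{cor:rigid})}

Let $t$ be the coordinate on $\PP^1$. Consider the complements $Y^\circ$ of finitely many hyperplanes in $\A^d_{\Qb(t)}$, defined by affine linear forms in $(x_1,\dots,x_d,t)$ with constant coefficients. Let $g$ be a product of powers of such forms. Let $\mathcal A\subset\mathcal K(\PP^1)$ be generated by the resulting classes $V_s$, $s\in\Q$.

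The untwisted cohomology of $Y^\circ$ is generated by products of logarithmic differentials, and these are horizontal. So $\hh(V_0)\equiv0$ and $\delta(V_0)=0$. By \eqref{eq:two}, every element of $\mathcal A$ has $\hh\equiv\xi'(-1)$ and $\delta=-\xi(-1)$ for some $\xi$ as in the corollary.

The group $\mathcal A$ contains the rank one connections of finite order and is stable under twisting by them. Let $\mu\in\Q\setminus\Z$, and let $S'$ be a sufficiently large finite set. By the Leray spectral sequence, if $W\in\mathcal A$ then also
\[
\big[R\Gamma\big(\A^1_x\setminus(S'\cup\{t\}),\,W\otimes(x-t)^\mu\big)\big]\in\mathcal A .
\]
For an actual connection $W$, this class differs from minus the middle convolution of $W$ by local terms at $S'$ and at infinity. These terms are sums of trivial connections and of Kummer connections $(t-x_i)^\mu$. So $\mathcal A$ is stable under middle convolution.

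By Katz's theorem \cite[Ch.~5]{Ka}, $V$ is obtained from a rank one system by such twists and middle convolutions. Hence $V\in\mathcal A$.

In particular $V$ is a summand of a pure geometric variation $W$. It can be cut out by a primitive idempotent in the parabolic subalgebra $F^0\operatorname{End}_\nabla(W)$, which is defined over $\Qb$. So its Hodge filtration is algebraic, and Proposition \ref{prop:hodge} gives the first claim.

The conjugate $V^{(a)}$ is obtained by the same operations, with all exponents multiplied by $a$. Its function is therefore $\sum\nu_jZ(w,ax_j)$, and \eqref{eq:dist} gives the second claim.\qed

\subsection{Canonical heights (proof of Corollary \ref{cor:teich})}

Choose $m>2$ with $F\subset\Q(\mu_m)$. The isogeny class $A\otimes_F\Q(\mu_m)$ contains an abelian variety $B$ with an action of $\mu_m$. We have $H^1(B)=\bigoplus_{b\in(\Z/m)^\times}W_b$, where $W_b=V_\tau$ for the image $\tau$ of $b$ in $\mathrm{Gal}(F/\Q)$. Each $W_b$ has rank two and trivial determinant. So, with $x^m=1$,
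\[
\sum_c[B]_c\,x^c=\prod_b\big(1-x^bW_b+x^{2b}\big).
\]

On variations with trivial determinant, both $\lambda=\ach$ and $\lambda=\delta$ satisfy
\[
\lambda(W\otimes W')=\rk W'\cdot\lambda(W)+\rk W\cdot\lambda(W').
\]
For $\ach$ this is the product rule for the arithmetic Chern character, applied to the metrics $h_r$ of Proposition \ref{prop:hodge}. The same rule then holds for $\epsilon_\chi$. Put $\omega=e^{2\pi i/m}$. Substituting $x=\omega^{a'}$, where $aa'=1$ in $\Z/m$, gives
\[
\sum_c\omega^c\,\epsilon_\chi([B]_{ac})=\prod_b(1-\omega^b)^2\cdot\sum_b\frac{\epsilon_\chi(W_{ab})}{4\sin^2(\pi b/m)} .
\]

Multiply by $\chi(a)$ and sum over $a$. The left hand side vanishes by \eqref{eq:general}. The algebraic number
\[
\sum_b\frac{\bar\chi(b)}{\sin^2(\pi b/m)}=\frac{2m^2}{\pi^2}\sum_{(n,m)=1}\frac{\bar\chi(n)}{n^2}
\]
is not zero. Hence $\sum_\tau\chi(\tau)\epsilon_\chi(V_\tau)$ vanishes modulo $\Qb\cdot\LL$ for every character $\chi$ of $\mathrm{Gal}(F/\Q)$.

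Summing over $\chi$ determines $\hh(V_{\rm id})$. The corollary follows from Proposition \ref{prop:hodge} and \eqref{eq:pet}.\qed

\begin{thebibliography}{EKMZ}
\bibitem[AB]{AB} R. Andreasson, R. J. Berman, \emph{Canonical heights, periods and the Hurwitz zeta function}, arXiv preprint (2024).
\bibitem[Ba]{Ba} M. Bainbridge, \emph{Euler characteristics of Teichm\"uller curves in genus two}, Geom. Topol. 11 (2007).
\bibitem[BCOV]{BCOV} M. Bershadsky, S. Cecotti, H. Ooguri, C. Vafa, \emph{Kodaira--Spencer theory of gravity and exact results for quantum string amplitudes}, Comm. Math. Phys. 165 (1994).
\bibitem[Bo]{Bo} J.-B. Bost, \emph{Potential theory and Lefschetz theorems for arithmetic surfaces}, Ann. Sci. \'Ec. Norm. Sup\'er. 32 (1999).
\bibitem[BM]{BM} I. Bouw, M. M\"oller, \emph{Teichm\"uller curves, triangle groups, and Lyapunov exponents}, Ann. of Math. 172 (2010).
\bibitem[D1]{D1} P. Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163 (1970).
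\bibitem[D2]{D2} P. Deligne, \emph{Le d\'eterminant de la cohomologie}, Contemp. Math. 67 (1987).
\bibitem[D3]{D3} P. Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie}, Progr. Math. 67 (1987).
\bibitem[EFW]{EFW} D. Eriksson, G. Freixas i Montplet, R. Wentworth, \emph{Complex Chern--Simons bundles in the relative setting}, arXiv:2109.02033.
\bibitem[EKMZ]{EKMZ} A. Eskin, M. Kontsevich, M. M\"oller, A. Zorich, \emph{Lower bounds for Lyapunov exponents of flat bundles on curves}, Geom. Topol. 22 (2018).
\bibitem[Fr]{Fr} J. Fres\'an, \emph{Periods of Hodge structures and special values of the gamma function}, Invent. Math. 208 (2017).
\bibitem[IKN]{IKN} L. Illusie, K. Kato, C. Nakayama, \emph{Quasi-unipotent logarithmic Riemann--Hilbert correspondences}, J. Math. Sci. Univ. Tokyo 12 (2005).
\bibitem[ILP]{ILP} A. Its, O. Lisovyy, A. Prokhorov, \emph{Monodromy dependence and connection formulae for isomonodromic tau functions}, Duke Math. J. 167 (2018).
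\bibitem[Ka]{Ka} N. Katz, \emph{Rigid local systems}, Ann. of Math. Stud. 139 (1996).
\bibitem[KKMS]{KKMS} G. Kempf, F. Knudsen, D. Mumford, B. Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. 339 (1973).
\bibitem[KRY]{KRY} S. Kudla, M. Rapoport, T. Yang, \emph{Modular forms and special cycles on Shimura curves}, Ann. of Math. Stud. 161 (2006).
\bibitem[Ku]{Ku} U. K\"uhn, \emph{Generalized arithmetic intersection numbers}, J. Reine Angew. Math. 534 (2001).
\bibitem[LS]{LS} F. Loeser, C. Sabbah, \emph{\'Equations aux diff\'erences finies et d\'eterminants d'int\'egrales de fonctions multiformes}, Comment. Math. Helv. 66 (1991).
\bibitem[MR1]{MR1} V. Maillot, D. R\"ossler, \emph{Conjectures sur les d\'eriv\'ees logarithmiques des fonctions $L$ d'Artin aux entiers n\'egatifs}, Math. Res. Lett. 9 (2002).
\bibitem[MR2]{MR2} V. Maillot, D. R\"ossler, \emph{Conjectures on the logarithmic derivatives of Artin $L$-functions II}, arXiv:1808.03068.
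\bibitem[Mc]{Mc} C. McMullen, \emph{Rigidity of Teichm\"uller curves}, Math. Res. Lett. 16 (2009).
\bibitem[Mo]{Mo} M. M\"oller, \emph{Variations of Hodge structures of a Teichm\"uller curve}, J. Amer. Math. Soc. 19 (2006).
\bibitem[Pe]{Pe} C. Peters, \emph{A criterion for flatness of Hodge bundles over curves and geometric applications}, Math. Ann. 268 (1984).
\bibitem[ST]{ST} T. Saito, T. Terasoma, \emph{Determinant of period integrals}, J. Amer. Math. Soc. 10 (1997).
\bibitem[Sch]{Sch} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).
\bibitem[St]{St} J. Steenbrink, \emph{Limits of Hodge structures}, Invent. Math. 31 (1976).
\bibitem[SZ]{SZ} J. Steenbrink, S. Zucker, \emph{Variation of mixed Hodge structure I}, Invent. Math. 80 (1985).
\bibitem[Yu]{Yu} X. Yuan, \emph{Modular heights of quaternionic Shimura curves}, arXiv preprint (2022).
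\end{thebibliography}
\end{document}
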